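\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[matrix,arrow]{xy}
\usepackage{hyperref}

\newtheorem{theor}{Theorem}
\renewcommand{\thetheor}{\Alph{theor}}
\newtheorem{co}[theor]{Corollary}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lm}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{re}[theor]{Remark}

\newcommand{\sssec}{\subsubsection}
\newcommand{\A}{\mathbb A}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Oo}{\mathcal O}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\unit}{\mathbf 1}
\newcommand{\Sm}{\mathrm{Sm}_k}
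\newcommand{\fet}{\text{\rm f\'et}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\spt}{\mathrm{sp}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\veff}{\mathrm{veff}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\FEt}{\mathrm{FEt}}
\newcommand{\FSyn}{\mathrm{FSyn}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\PSh}{\mathrm{PSh}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\NSym}{\mathrm{NSym}}
\newcommand{\Free}{\mathrm{Free}}
\newcommand{\Lmot}{\mathrm{L}_{\mathrm{mot}}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\uGW}{\underline{\mathrm{GW}}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\MSL}{\mathrm{MSL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Spec}{\operatorname{Spec}}

\title[Finite \'etale schemes and the motivic sphere]{Finite \'etale schemes and \\ the motivic sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

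\begin{abstract}
We prove the motivic Barratt--Priddy--Quillen theorem for finite \'etale schemes: over a field of characteristic zero, the infinite $\Pp^1$-loop space of the sphere spectrum is the motivic localization of the group completion of the stack of finite \'etale schemes. More generally, effective motivic spectra are equivalent to motivic $S^1$-spectra with finite \'etale transfers. As applications we obtain a motivic Snaith splitting, a description of Voevodsky's motives by finite \'etale transfers, and a model for the unit map of $\MSL$ without framings.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Topology has two geometric descriptions of the sphere spectrum. The Pontryagin--Thom construction describes it by framed manifolds. The theorem of Barratt, Priddy and Quillen~\cite{BP,Segal} needs much less: $\Omega^\infty\mathbb S$ is the group completion of the groupoid $\coprod_n B\Sigma_n$ of finite sets. This second description underlies Segal's recognition principle and the stable splitting of $\Omega^\infty\Sigma^\infty X$~\cite{Snaith}.

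In motivic homotopy theory, the known models follow the first description. Garkusha and Panin, partly with Ananyevskiy and Neshitov, computed infinite $\Pp^1$-loop spaces by Voevodsky's framed correspondences~\cite{GP,AGP}. Building on this, Elmanto, Hoyois, Khan, Sosnilo and Yakerson identified $\Omega^\infty_T\unit$ with the group completion of the moduli stack of finite syntomic schemes whose cotangent complex is trivialized in K-theory~\cite{deloop1}. They found similar models for Thom spectra~\cite{deloop3}, and Yakerson used these to compare the homotopy modules of $\unit$ and $\MSL$ through geometric generators and relations~\cite{Yakerson}. In all these models the generators are schemes with arbitrary complete intersection singularities, carrying additional data.

The algebraic counterpart of a finite set is a finite \'etale scheme, and it is natural to ask whether finite \'etale schemes already suffice. According to~\cite[Section~2]{Hornbostel}, Morel conjectured a motivic Barratt--Priddy--Quillen theorem in an unpublished draft, and suggested a connection with Serre's splitting principle for \'etale algebras. Let $\FEt=\coprod_n B_{\text{\'et}}\Sigma_n$ be the stack of finite \'etale schemes, a commutative monoid under disjoint union. We prove the following.

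\begin{theor}[see Corollary~\ref{cor:bpq}]\label{A}
Let $k$ be a field of characteristic $0$. There is a canonical equivalence of motivic spaces
\[
\Lmot(\FEt^{\gp})\xrightarrow{\ \sim\ }\Omega^\infty_T\unit .
\]
\end{theor}

Theorem~\ref{A} is a consequence of a recognition principle. Write $\SH^{S^1,\fet}(k)$ for the $\infty$-category of $\A^1$-invariant Nisnevich sheaves of spectra on $\Sm$ with coherent transfers along finite \'etale maps.

\begin{theor}[see Theorem~\ref{thm:main} and Corollary~\ref{cor:recognition}]\label{B}
Let $k$ be a field of characteristic $0$. There is a symmetric monoidal equivalence
\[
\SH^{S^1,\fet}(k)\xrightarrow{\ \sim\ }\SH^{\eff}(k).
\]
A motivic space is an infinite $\Pp^1$-loop space if and only if it admits finite \'etale transfers for which it is grouplike and $\upi_0$ is strictly $\A^1$-invariant.
\end{theor}

We know of three earlier results in this direction. Ayoub proved that, in characteristic $0$, effective \'etale motives with rational coefficients do not change when transfers are added~\cite[Appendix~B]{Ayoub}. Bachmann proved that $\SH^{S^1,\fet}(k)$ becomes equivalent to $\SH(k)$ after inverting the Tate object $T$~\cite{Bachmann}. Recently, Bachmann and Hopkins built the $p$-local motivic Eilenberg--Mac Lane spaces in characteristic $p$ from finite \'etale transfers and norms, by a computation of homology~\cite{BHop}.

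Bachmann's theorem is one of our inputs. It does not determine infinite loop spaces, because for that one needs a cancellation theorem. Voevodsky's proof of cancellation~\cite{Voevodsky} is not available for finite \'etale transfers: it intersects correspondences with divisors, and this creates ramification.

Our proof instead compares framed and finite \'etale transfers directly. We filter framed correspondences by the multiplicities of their points, and show that each step attaches a \emph{free} cell in the category of sheaves with finite \'etale transfers. The $r$-th cell is supported on the schemes of degree $r$ that are concentrated at one point. A map from such a scheme to a smooth scheme $Y$ can be contracted to a constant map, so the cells depend linearly on $Y$. It follows that a framed structure is just a module structure over one commutative algebra $R$ in $\SH^{S^1,\fet}(k)$. By Bachmann's theorem, the unit map of $R$ becomes an equivalence after inverting $T$. A version of Serre's splitting principle shows that it is also an isomorphism on $\upi_0$. These two facts force it to be an equivalence. For the strategy of building commutative monoids from free cells in topology, see~\cite{GKRW}.

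Theorem~\ref{B} determines the stable homotopy type of infinite loop spaces of suspension spectra. Let $D_n$ be the $n$-th motivic extended power~\cite{BEH}.

\begin{co}[see Corollary~\ref{cor:snaith}]
For every connected pointed motivic space $X$ over a field of characteristic $0$,
\[
\Sigma^\infty_T(\Omega^\infty_T\Sigma^\infty_TX)_+\simeq\bigoplus_{n\geqslant0}D_n(\Sigma^\infty_TX).
\]
\end{co}

It also removes ramified correspondences from the definition of motives, and framings from the description of the unit map studied in~\cite{Yakerson}.

\begin{co}[see Corollaries~\ref{cor:dm} and~\ref{cor:msl}]
Let $k$ be a field of characteristic $0$. Voevodsky's $\mathrm{DM}^{\eff}(k)$ is the $\infty$-category of modules over the constant sheaf $\Z$ in $\SH^{S^1,\fet}(k)$. On infinite loop spaces, the unit map $\unit\to\MSL$ is induced by the inclusion of finite \'etale schemes into oriented finite syntomic schemes.
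\end{co}

\begin{re}
The condition on $\upi_0$ in Theorem~\ref{B} cannot be omitted (Remark~\ref{rem:sharp}). Our proof uses the hypothesis on the characteristic in an essential way, in Lemma~\ref{lm:labels}, and we make no claim in positive characteristic.
\end{re}

\subsection*{Notation}
From now on $k$ is a field of characteristic $0$, $\Sm$ is the category of smooth separated $k$-schemes of finite type, and $\pt=\Spec k$. We write $\HH(k)$, $\SH^{S^1}(k)$ and $\SH(k)$ for the $\infty$-categories of motivic spaces, $S^1$-spectra and $T$-spectra, where $T=\A^1/(\A^1-0)$. Motivic localization is denoted by $\Lmot$, and $\omega^\infty\colon\SH(k)\to\SH^{S^1}(k)$ is the right adjoint of stabilization. The objects $\Sigma^\infty_TY_+$, $Y\in\Sm$, generate $\SH^{\eff}(k)$ as a localizing subcategory, and $\SH^{\veff}(k)$ under colimits and extensions.

We write $\PSh_\Sigma$ for presheaves of spaces that take finite sums to products. Commutative monoids are understood in the $\mathcal E_\infty$ sense, and $M^{\gp}$ is the objectwise group completion. Nisnevich homotopy sheaves are denoted by $\upi_i$. Presheaves on $\Sm$ are evaluated on field extensions of $k$, and on other filtered colimits of smooth algebras, by passing to the colimit. Nisnevich-local equivalences are detected on henselizations of smooth schemes at points. Finally, $\uGW$ is the Nisnevich sheaf of Grothendieck--Witt rings.

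\section{Finite \'etale and framed correspondences}

In this section we set up the two kinds of transfers to be compared, and state the known results that we use.

\subsection{Main definitions and functoriality}

\begin{df}
Let $S,Y\in\Sm$. A \emph{finite \'etale correspondence} from $S$ to $Y$ is a span $S\leftarrow Z\to Y$ with $Z\to S$ finite \'etale. A \emph{framed correspondence} is a span with $Z\to S$ finite syntomic, together with a \emph{framing}, that is, a path in $K(Z)$ from the class of the cotangent complex $L_{Z/S}$ to $0$. The spaces of these correspondences are denoted by $h^{\fet}(Y)(S)$ and $h^{\fr}(Y)(S)$. In particular, $\FEt=h^{\fet}(\pt)$.
\end{df}

\sssec{}
These are the mapping spaces of semiadditive symmetric monoidal $\infty$-categories whose objects are the smooth $k$-schemes. A finite \'etale map has zero cotangent complex, hence a canonical framing, and there are symmetric monoidal functors~\cite[Section~4]{deloop1}
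\[
\Sm\xrightarrow{\ \gamma\ }\Corr^{\fet}\xrightarrow{\ \epsilon\ }\Corr^{\fr}.
\]
For $\tau\in\{\fet,\fr\}$ put $\PSh^\tau=\PSh_\Sigma(\Corr^\tau)$, with the Day convolution. Its objects take values in commutative monoids, and its colimits are computed objectwise in commutative monoids. We write $\gamma_*,\epsilon_*$ for the restriction functors and $\gamma^*,\epsilon^*$ for their symmetric monoidal left adjoints.

For $W\in\PSh_\Sigma(\Sm)$, the space $(\gamma^*W)(S)$ consists of pairs $(S',w)$, with $S'\to S$ finite \'etale and $w\in W(S')$. Indeed, both sides preserve sifted colimits in $W$, and they agree on representable presheaves.

\sssec{}
Let $\HH^\tau(k)\subset\PSh^\tau$ consist of the objects whose restriction to $\Sm$ is a motivic space. Define $\SH^{S^1,\tau}(k)$ in the same way with presheaves of spectra. We abbreviate
\[
\C=\SH^{S^1,\fet}(k),\qquad \D=\SH^{S^1,\fr}(k).
\]
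There is a symmetric monoidal left adjoint
\[
\PSh^\tau\to\SH^{S^1,\tau}(k),\qquad M\mapsto M^{\spt},
\]
which regards $M^{\gp}$ as a presheaf of connective spectra and applies $\Lmot$. Its right adjoint is the objectwise $\Omega^\infty$. We write $\Sigma^\infty_{\fet}\colon\HH(k)_*\to\C$ for the free functor, so that $\Sigma^\infty_{\fet}W_+=(\gamma^*W)^{\spt}$.

\begin{lm}\label{lm:forget}
The functors $\gamma_*$ and $\epsilon_*$, on presheaves of spaces or of spectra, are conservative and commute with $\Lmot$. The induced functors $\D\to\C\to\SH^{S^1}(k)$ preserve colimits.
\end{lm}

\begin{proof}
For $\gamma_*\epsilon_*$ this is proved in~\cite[Section~3.2]{deloop1}, so it suffices to treat $\gamma_*$, where the same argument applies. The functor $\gamma_*$ is conservative, preserves sifted colimits and takes finite sums to products. Hence we only have to check that it takes the generating motivic equivalences to motivic equivalences. The map $h^{\fet}(Y\times\A^1)\to h^{\fet}(Y)$ is an $\A^1$-homotopy equivalence. The \v Cech nerve of a Nisnevich cover of $Y$ gives a stalkwise resolution of $h^{\fet}(Y)$, because a finite scheme over a henselian local scheme is a sum of henselian local schemes.
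\end{proof}

\begin{lm}\label{lm:t}
Let $\C_{\geqslant0}$ be generated under colimits and extensions by the objects $\Sigma^\infty_{\fet}Y_+$, $Y\in\Sm$. It is closed under tensor products, and it is the connective part of a $t$-structure for which $\gamma_*\colon\C\to\SH^{S^1}(k)$ is $t$-exact.
\end{lm}

\begin{proof}
The generators are closed under tensor products. The functor $\gamma_*$ is left $t$-exact by adjunction. It is right $t$-exact by Lemma~\ref{lm:forget} and Morel's theorem that $\Lmot$ preserves connective sheaves of spectra~\cite{MorelConn}.
\end{proof}

\begin{lm}\label{lm:deloop}
Let $M\in\PSh^{\fet}$ and $G=\Lmot(M^{\gp})$. If $\upi_0G$ is strictly $\A^1$-invariant, then $G\to\Omega^\infty M^{\spt}$ is an equivalence.
\end{lm}

\begin{proof}
We have $M^{\spt}\simeq G^{\spt}$, and $G$ is grouplike because $\Lmot$ preserves finite products. Regard $G$ as a presheaf of connective spectra, and let $\mathbf G$ be its Nisnevich sheafification. Then $\Omega^\infty\mathbf G=G$. The abelian sheaves $\upi_iG$, $i\geqslant1$, are strictly $\A^1$-invariant by~\cite[Theorems~5.46 and~6.1]{MorelBook}. So all homotopy sheaves of $\mathbf G$ are strictly $\A^1$-invariant. Hence $\mathbf G$ is $\A^1$-invariant, and $\mathbf G=G^{\spt}$.
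\end{proof}

\subsection{Recollection on $T$-stabilization}

\begin{theorem}[Elmanto--Hoyois--Khan--Sosnilo--Yakerson]\label{thm:framed}
The free functor $\SH(k)\to\D[T^{-1}]$ is an equivalence. The functor $\D\to\D[T^{-1}]\simeq\SH(k)$ is fully faithful, with essential image $\SH^{\eff}(k)$.
\end{theorem}

\begin{theorem}[Bachmann]\label{thm:bachmann}
The free functor $\SH(k)\to\C[T^{-1}]$ is an equivalence.
\end{theorem}

The first result is~\cite[Theorems~3.5.12 and~3.5.14]{deloop1}, and the second is~\cite[Theorem~1.1]{Bachmann}. Together they show that $\epsilon^*\colon\C\to\D$ becomes an equivalence after inverting $T$.

\sssec{}\label{sssec:R}
Consider the commutative algebra
\[
R=\epsilon_*(\unit_\D)=(\epsilon_*h^{\fr}(\pt))^{\spt}\in\C .
\]
By Theorem~\ref{thm:framed}, its underlying $S^1$-spectrum is $\omega^\infty\unit$. It is connective, and $\upi_0R=\uGW$ is strictly $\A^1$-invariant by Morel's computation~\cite[Theorem~6.40]{MorelBook}. The unit $\unit_\C\to R$ gives a map $\FEt\to\Omega^\infty_T\unit$. On $\upi_0$, this map sends a finite \'etale algebra to its trace form. Indeed, framed transfers along finite \'etale maps are the usual transfers of $\SH(k)$ by~\cite[Section~3]{deloop2}, and these are computed over fields in~\cite[Theorem~1.9]{Hoyois}, which suffices since $\uGW$ is unramified.

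\section{Infinite loop spaces via finite \'etale correspondences}

In this section we state the main theorem and derive its consequences. The proof is given in Section~\ref{sec:proof}.

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
The functor $\epsilon^*\colon\SH^{S^1,\fet}(k)\to\SH^{S^1,\fr}(k)$ is an equivalence.
\end{theorem}

Combining this with Theorem~\ref{thm:framed}, we get a symmetric monoidal equivalence $\C\simeq\SH^{\eff}(k)$. It sends $\Sigma^\infty_{\fet}X$ to $\Sigma^\infty_TX$, and hence $\C_{\geqslant0}$ to $\SH^{\veff}(k)$. Its inverse sends $E$ to $\omega^\infty E$ with its finite \'etale transfers. In particular, tensoring with $\Gm$ is fully faithful on $\C$, which is the cancellation theorem for finite \'etale transfers.

\begin{cor}\label{cor:recognition}
The functor $\Omega^\infty_T$ identifies $\SH^{\veff}(k)$ with the full subcategory of $\HH^{\fet}(k)$ consisting of the grouplike objects $M$ such that $\upi_0M$ is strictly $\A^1$-invariant.
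\end{cor}

\begin{proof}
Consider the adjunction between $(-)^{\spt}$ and $\Omega^\infty\colon\C_{\geqslant0}\to\HH^{\fet}(k)$. Every object $\Omega^\infty E$ has the stated properties, and the unit is an equivalence on all objects with these properties by Lemma~\ref{lm:deloop}. The functor $\Omega^\infty$ is conservative on $\C_{\geqslant0}$, so the counit is an equivalence as well.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $M$ be the free \'etale sheaf of abelian groups on $\Gm$. Like every abelian \'etale sheaf, it has finite \'etale transfers. For connected $S\in\Sm$, the group $M(S)$ is free on the pairs $(S',u)$, where $S'$ is a connected finite \'etale $S$-scheme and $u\in\Oo(S')^\times$ generates $k(S')$ over $k(S)$. In characteristic $0$ such pairs over $S\times\A^1$ come from $S$, so $M$ is a grouplike object of $\HH^{\fet}(k)$. But $M$ is not strictly $\A^1$-invariant. Otherwise the map $u\mapsto(u)-(1)$ would factor through $\mathbf K^{MW}_1$ by~\cite[Theorem~3.37]{MorelBook}, and the Steinberg relation would give $(-2)+(1)=(2)+(-1)$ in the free abelian group $M(k)$.
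\end{rem}

\subsection{Applications}

Let $\Free\colon\HH(k)_*\to\HH^{\fet}(k)$ be the left adjoint of the forgetful functor. Thus $\Free(X)$ is the motivic localization of the cofiber of $\gamma^*(\pt)\to\gamma^*X$. Informally, it is the space of finite \'etale schemes with labels in $X$, in which components labelled by the base point are discarded.

\begin{cor}\label{cor:bpq}
There are canonical equivalences:
\begin{enumerate}
\item $\Lmot(\FEt^{\gp})\simeq\Omega^\infty_T\unit$;
\item $\Free(X)\simeq\Omega^\infty_T\Sigma^\infty_TX$, for every connected pointed motivic space $X$;
\item $\Omega\,\Lmot B\,h^{\fet}(Y)\simeq\Omega^\infty_T\Sigma^\infty_TY_+$, for every $Y\in\Sm$, where $B$ is the bar construction.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, $\Omega^\infty_T\Sigma^\infty_TX\simeq\Omega^\infty\Sigma^\infty_{\fet}X$ for every pointed $X$. It remains to apply Lemma~\ref{lm:deloop}. In (1), its hypothesis is Proposition~\ref{prop:pi0} below. In (2) and (3), it holds because the cofiber of $\gamma^*(\pt)\to\gamma^*X$ and the presheaf $Bh^{\fet}(Y)$ have connected stalks, and $\Lmot$ preserves this property~\cite[\S2, Corollary~3.22]{MV}.
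\end{proof}

Recall that the free normed spectrum on $E\in\SH(k)$ is $\NSym(E)=\bigoplus_{n\geqslant0}D_n(E)$; see~\cite[Section~16]{Norms} and~\cite{BEH}.

\begin{cor}\label{cor:snaith}
Let $X$ be a connected pointed motivic space. Then
\[
\Sigma^\infty_T(\Omega^\infty_T\Sigma^\infty_TX)_+\simeq\NSym(\Sigma^\infty_TX)=\bigoplus_{n\geqslant0}D_n(\Sigma^\infty_TX).
\]
\end{cor}

\begin{proof}
The objects of $\HH^{\fet}(k)$ are the normed monoids in $\HH(k)$, see~\cite[Section~4]{BHop}. The functor $\Sigma^\infty_T(-)_+$ is compatible with norms, so its adjunction with $\Omega^\infty_T$ lifts to an adjunction between normed monoids and normed spectra~\cite[Sections~4 and~8]{Norms}. The lifted left adjoint sends $\Free(W_+)$ to $\NSym(\Sigma^\infty_TW_+)$. Since $\Free(X)$ is the cofiber of $\Free(\pt_+)\to\Free(X_+)$, it is sent to the pushout of normed spectra
\[
\unit\longleftarrow\NSym(\unit)\longrightarrow\NSym(\unit\oplus\Sigma^\infty_TX)\simeq\NSym(\unit)\otimes\NSym(\Sigma^\infty_TX).
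\]
This pushout is $\NSym(\Sigma^\infty_TX)$. Now use Corollary~\ref{cor:bpq}(2).
\end{proof}

\begin{cor}\label{cor:dm}
Let $\Z\in\C$ be the constant sheaf, with transfers given by the degree. Then $\mathrm{DM}^{\eff}(k)\simeq\Mod_{\Z}(\C)$.
\end{cor}

\begin{proof}
The spectrum $H\Z$ is effective~\cite{Slice}, and $\omega^\infty H\Z=\Z$. Hence $\Mod_\Z(\C)$ is equivalent to $\Mod_{H\Z}(\SH^{\eff}(k))$. The latter is $\mathrm{DM}^{\eff}(k)$, because $\Mod_{H\Z}(\SH(k))\simeq\mathrm{DM}(k)$ by~\cite{RO}, and $\mathrm{DM}^{\eff}(k)\to\mathrm{DM}(k)$ is fully faithful by~\cite{Voevodsky}.
\end{proof}

Let $\FSyn^{\mathrm{or}}$ be the stack of finite syntomic schemes $Z\to S$ with a trivialization of $\det L_{Z/S}$. It contains $\FEt$, through the canonical trivialization.

\begin{cor}\label{cor:msl}
The map $\Omega^\infty_T\unit\to\Omega^\infty_T\MSL$ induced by the unit of $\MSL$ is obtained from $\FEt\to\FSyn^{\mathrm{or}}$ by group completion and motivic localization.
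\end{cor}

\begin{proof}
By~\cite[Section~3.4]{deloop3}, it is obtained in this way from the forgetful map $h^{\fr}(\pt)\to\FSyn^{\mathrm{or}}$. Precompose with $\FEt\to h^{\fr}(\pt)$ and use Corollary~\ref{cor:bpq}(1).
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first show that $\D$ is the $\infty$-category of $R$-modules in $\C$, and then that $\unit_\C\to R$ is an isomorphism on $\upi_0$. From now on we regard $h^{\fr}(Y)$ as an object of $\PSh^{\fet}$, omitting $\epsilon_*$.

\subsection{The filtration by multiplicity}

\sssec{}
Let $Z\to S$ be finite locally free. The \emph{multiplicity} of a point $z\in Z$ is the length of the geometric fiber at a point above $z$. We call $s\in S$ \emph{punctual} if the geometric fiber over $s$ has exactly one point. In characteristic $0$, the number of points of a geometric fiber is the rank of its trace form. So if $Z\to S$ has degree $r\geqslant1$, the punctual points form a closed subset of $S$.

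Let $F_r(Y)\subset h^{\fr}(Y)$ consist of the correspondences all of whose points have multiplicity at most $r$. This condition is preserved by base change, by disjoint unions and by composition with finite \'etale maps $S'\to S$. We obtain an exhaustive filtration by subobjects in $\PSh^{\fet}$:
\[
0=F_0(Y)\subset F_1(Y)\subset F_2(Y)\subset\dots\subset h^{\fr}(Y).
\]
For $r\geqslant1$, let $V_r(Y)\in\PSh_\Sigma(\Sm)$ be the presheaf of framed correspondences of degree $r$. Let $V_r^\circ(Y)=V_r(Y)\cap F_{r-1}(Y)$ be the subpresheaf of those with no punctual point. When $Y=\pt$ we write $F_r$, $V_r$ and $V_r^\circ$. By adjunction there is a commutative square in $\PSh^{\fet}$:
\[
\mathcal Q_r(Y)\colon\qquad
\vcenter{\xymatrix{
\gamma^*V_r^\circ(Y)\ar[r]\ar[d]&\gamma^*V_r(Y)\ar[d]\\
F_{r-1}(Y)\ar[r]&F_r(Y).
}}
\]

\begin{prop}\label{prop:cells}
The square $\mathcal Q_r(Y)$ is a pushout locally in the Nisnevich topology. In particular, there is a cofiber sequence in $\C$
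\[
F_{r-1}(Y)^{\spt}\to F_r(Y)^{\spt}\to\Sigma^\infty_{\fet}\big(V_r(Y)/V_r^\circ(Y)\big).
\]
\end{prop}

\begin{proof}
Let $S$ be the henselization of a smooth scheme at a point. We must show that $\mathcal Q_r(Y)(S)$ is a pushout of commutative monoids. Write $\mathrm{Sym}(A)$ for the free commutative monoid on a space $A$.

A finite $S$-scheme is uniquely a finite sum of local schemes. A framing, or a map to $Y$, is given separately on each summand. Hence $h^{\fr}(Y)(S)=\mathrm{Sym}(A)$, where $A$ is the space of correspondences with $Z$ local. Write $A=\coprod_{m\geqslant1}A_m$, according to the multiplicity $m$ of the closed point of $Z$.

The residue field of such a $Z$ is separable over that of $S$. By Hensel's lemma, $Z\to S$ factors, uniquely up to unique isomorphism, as
\[
Z\to S'\to S,
\]
where $S'$ is local and finite \'etale over $S$, and $Z\to S'$ is an isomorphism on residue fields. The map $Z\to S'$ is finite syntomic of degree $m$, and $L_{Z/S}\simeq L_{Z/S'}$. In particular, all points of $Z$ have multiplicity at most $m$. Therefore
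\[
F_r(Y)(S)=\mathrm{Sym}(A_{<r}\sqcup A_r),\qquad F_{r-1}(Y)(S)=\mathrm{Sym}(A_{<r}),
\]
where $A_{<r}=\coprod_{m<r}A_m$.

Similarly, $(\gamma^*V_r(Y))(S)$ is free on the space of pairs $(S',w)$, where $S'$ is local and finite \'etale over $S$ and $w\in V_r(Y)(S')$. Write this space as $B\sqcup N$, where $N$ consists of the pairs for which the closed point of $S'$ is punctual. The punctual locus is closed and $S'$ is local, so $B$ consists exactly of the pairs with $w\in V_r^\circ(Y)(S')$. The closed point of $S'$ is punctual if and only if the scheme $Z$ underlying $w$ is local with the same residue field as $S'$. By the existence and uniqueness of the factorization above, composition with $S'\to S$ is thus an equivalence $N\to A_r$.

So $\mathcal Q_r(Y)(S)$ has the form
\[
\xymatrix{
\mathrm{Sym}(B)\ar[r]\ar[d]&\mathrm{Sym}(B\sqcup N)\ar[d]\\
\mathrm{Sym}(A_{<r})\ar[r]&\mathrm{Sym}(A_{<r}\sqcup A_r),
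}
\]
where the right vertical map restricts to the equivalence $N\to A_r$. This is a pushout.
\end{proof}

\subsection{The projection formula}

Let $c\colon Y\times V_r\to V_r(Y)$ send a pair $(y\colon S\to Y,\ Z\to S)$ to the correspondence with the constant map $Z\to S\xrightarrow{y}Y$. The proof of the next lemma compares two \'etale neighborhoods, as in the proof of the purity theorem of~\cite{MV}.

\begin{lm}\label{lm:labels}
Let $Y$ be an affine scheme with an \'etale map $\pi\colon Y\to\A^j$. Then $c$ induces a motivic equivalence
\[
Y_+\wedge(V_r/V_r^\circ)\to V_r(Y)/V_r^\circ(Y).
\]
\end{lm}

\begin{proof}
The presheaf $V_r$ is the colimit of the smooth schemes $S$ that map to it. Colimits of presheaves are universal, so it suffices to prove the claim after pulling back along a map $S\to V_r$. This map gives a finite locally free scheme $Z\to S$ of degree $r$. Let $S_0\subset S$ be the punctual locus with its reduced structure, and let $U=S-S_0$. The subscripts $0$ and $U$ will denote base change to $S_0$ and to $U$.

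The pullback of $V_r(Y)$ is the Weil restriction $W=\mathrm R_{Z/S}(Y\times Z)$, whose points over an $S$-scheme $S'$ are the maps $Z_{S'}\to Y$. Put $P=Y\times S$. We have to show that $c\colon P/P_U\to W/W_U$ is a motivic equivalence.

Let $E=\mathrm R_{Z/S}(\A^j\times Z)$, a vector bundle over $S$. The map $W\to E$ induced by $\pi$ is \'etale and affine. The normalized trace $\frac1r\mathrm{Tr}\colon\Oo_Z\to\Oo_S$ defines a map of vector bundles $t\colon E\to\A^j\times S$, which is split by the constant maps. Put
\[
W'=P\times_{\A^j\times S,\,t}E .
\]
Then $W'$ is \'etale over $E$, and it is a vector bundle over $P$. Its zero section $c'\colon P\to W'$ has the same composite with the projection to $E$ as $c$.

We claim that there is an isomorphism $\phi\colon W_0\to W'_0$ over $E_0$ with $\phi c=c'$. On each geometric fiber over $S_0$, the normalized trace is the residue homomorphism of a local Artin algebra. Since $S_0$ is reduced, $\frac1r\mathrm{Tr}\colon\Oo_{Z_0}\to\Oo_{S_0}$ is a ring homomorphism, and its kernel is nilpotent. It defines a section $\sigma\colon S_0\to Z_0$ which is a nilpotent thickening. For an $S_0$-scheme $S'$ and a map $g\colon Z_{S'}\to Y$, set
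\[
\phi(g)=(g\sigma,\ \pi g).
\]
This lies in $W'_0$ because $t(\pi g)=\pi g\sigma$. It is a bijection on $S'$-points by the infinitesimal lifting property of the \'etale map $\pi$. This proves the claim.

The graph $\Gamma$ of $\phi$ is a section of the separated \'etale map $(W\times_EW')_0\to W_0$, so it is open and closed in $(W\times_EW')_0$. Let $W''\subset W\times_EW'$ be the open subscheme obtained by removing $(W\times_EW')_0-\Gamma$. The projections $W''\to W$ and $W''\to W'$ are \'etale, and they are isomorphisms over $S_0$. Moreover, $(c,c')$ maps $P$ into $W''$. We get a commutative diagram
\[
\xymatrix{
&P/P_U\ar[dl]_{c}\ar[d]\ar[dr]^{c'}&\\
W/W_U&W''/W''_U\ar[l]\ar[r]&W'/W'_U.
}
\]
The horizontal maps are motivic equivalences by Nisnevich excision, and $c'$ is one by homotopy invariance. Hence so is $c$.
\end{proof}

\begin{prop}\label{prop:projection}
For every $E\in\C$, the assembly map $E\otimes R\to\epsilon_*\epsilon^*E$ is an equivalence. The functor $\epsilon^*\colon\C\to\D$ is identified with the free module functor $\C\to\Mod_R(\C)$.
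\end{prop}

\begin{proof}
Both sides preserve colimits by Lemma~\ref{lm:forget}. So we may assume that $E=\Sigma^\infty_{\fet}Y_+$, with $Y$ as in Lemma~\ref{lm:labels}. The assembly map is then obtained by applying $(-)^{\spt}$ to the map
\[
a\colon h^{\fet}(Y)\otimes h^{\fr}(\pt)\to h^{\fr}(Y)
\]
in $\PSh^{\fet}$ that sends a framed scheme $Z\to S$ to the correspondence $Y\times S\leftarrow Y\times Z\to Y$.

This operation does not change multiplicities, so $a$ restricts to maps $a_r\colon h^{\fet}(Y)\otimes F_r\to F_r(Y)$. On $h^{\fet}(Y)\otimes\gamma^*V_r=\gamma^*(Y\times V_r)$, the map $a$ is adjoint to $c\colon Y\times V_r\to V_r(Y)\subset h^{\fr}(Y)$. Since $F_{r-1}(Y)$ and $F_r(Y)$ are subobjects of $h^{\fr}(Y)$, these maps form, with no further choices, a map of squares
\[
h^{\fet}(Y)\otimes\mathcal Q_r(\pt)\to\mathcal Q_r(Y).
\]
By Proposition~\ref{prop:cells}, the map that $a_{r-1}^{\spt}$ and $a_r^{\spt}$ induce on cofibers is therefore $\Sigma^\infty_{\fet}$ of the map in Lemma~\ref{lm:labels}. By induction every $a_r^{\spt}$ is an equivalence, and so is their colimit $a^{\spt}$.

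It follows that $E\otimes\epsilon_*D\to\epsilon_*(\epsilon^*E\otimes D)$ is an equivalence whenever $D$ is in the image of $\epsilon^*$. This image generates $\D$ under colimits, so the same holds for all $D$. As $\epsilon_*$ is conservative and preserves colimits, the second assertion follows from~\cite[Proposition~5.29]{MNN}.
\end{proof}

\begin{cor}\label{cor:idempotent}
Let $C$ be the cofiber of the unit map $\unit_\C\to R$. Then $C\otimes R=0$.
\end{cor}

\begin{proof}
Let $\sigma\colon\C\to\C[T^{-1}]$ be the stabilization functor. Formation of module categories commutes with base change~\cite[Theorem~4.8.4.6]{HA}. So Proposition~\ref{prop:projection} identifies $\C[T^{-1}]\to\D[T^{-1}]$ with the free module functor for the algebra $\sigma R$. This functor is an equivalence by Theorems~\ref{thm:framed} and~\ref{thm:bachmann}. Hence $\unit\to\sigma R$ is an equivalence, that is, $\sigma C=0$.

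Consequently $\epsilon^*C$ vanishes in $\D[T^{-1}]$. Since $\D\to\D[T^{-1}]$ is fully faithful, $\epsilon^*C=0$. Therefore $C\otimes R\simeq\epsilon_*\epsilon^*C=0$.
\end{proof}

\subsection{The zeroth homotopy sheaf}

\sssec{}
Put $G=\Lmot(\FEt^{\gp})$. By Section~\ref{sssec:R}, there is a homomorphism $\tr\colon G\to\uGW$ given by trace forms. We write $[E]$ for the class in $\pi_0G$ of a finite \'etale algebra $E$. For a unit $a$, let $q(a)$ be the class of the quadratic algebra with equation $x^2=a$. Then
\[
q(ab^2)=q(a),\qquad q(1)=2,\qquad \tr q(a)=\langle2\rangle+\langle2a\rangle .
\]

Let $F$ be a field extension of $k$. For a closed point $P\in\A^1_F=\Spec F[t]$, let $\Oo_P$ be the henselization of the local ring at $P$, and $K_P$ its fraction field.

\begin{lm}\label{lm:glue}
Let $\xi\in\pi_0G(F(t))$. Suppose that for every closed point $P$ we are given $\xi_P\in\pi_0G(\Oo_P)$ with the same image as $\xi$ in $\pi_0G(K_P)$. Then for any two $F$-rational points $P$ and $Q$, the elements $\xi_P$ and $\xi_Q$ have the same specialization in $\pi_0G(F)$.
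\end{lm}

\begin{proof}
The element $\xi$ is defined on a nonempty open subset $U\subset\A^1_F$, which we may assume to omit $P$ and $Q$. Nisnevich descent gives an equivalence
\[
G(\A^1_F)\simeq G(U)\times_{\prod G(K_{P'})}\prod G(\Oo_{P'}),
\]
with products over the finitely many points $P'\notin U$. So some element of $\pi_0G(\A^1_F)$ restricts to $\xi_{P'}$ for each of these points. By $\A^1$-invariance it has the same value at $P$ and at $Q$.
\end{proof}

\begin{lm}\label{lm:section}
There is a homomorphism $s\colon\GW(F)\to\pi_0G(F)$ with
\[
s\langle a\rangle=q(2a)-q(2)+1 .
\]
It satisfies $\tr\circ s=\mathrm{id}$, and $s(\tr[E])=[E]$ for every \'etale $F$-algebra $E$ of degree at most $2$.
\end{lm}

\begin{proof}
Let $a,b\in F^\times$ with $d=a+b\ne0$. Consider
\[
\xi=q(t)+q(d-t)-q\big(dt(d-t)\big)\in\pi_0G(F(t)).
\]
For $P\ne0,d$, the same formula defines $\xi_P$. In $\Oo_0$, the unit $d(d-t)$ has residue $d^2$, so it is a square. The first and third terms therefore cancel over $K_0$, and we may take $\xi_0=q(d-t)$. Likewise $dt$ is a square in $\Oo_d$, and we may take $\xi_d=q(t)$. Applying Lemma~\ref{lm:glue} to the points $a$ and $0$, we get
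\[
q(a)+q(b)=q(a+b)+q\big(ab(a+b)\big).\tag{$*$}
\]

The abelian group $\GW(F)$ is generated by the forms $\langle a\rangle$, subject to the relations $\langle ab^2\rangle=\langle a\rangle$ and $\langle a\rangle+\langle b\rangle=\langle a+b\rangle+\langle ab(a+b)\rangle$~\cite[Chapter~II, \S4]{Lam}. These are respected by $s$, by $(*)$ applied to $2a$ and $2b$. Moreover,
\[
\tr s\langle a\rangle=(\langle2\rangle+\langle a\rangle)-(\langle2\rangle+\langle1\rangle)+\langle1\rangle=\langle a\rangle .
\]
Clearly $s\langle1\rangle=1$. Finally, $(*)$ with $a=b=1$ gives $2q(2)=4$, so that
\[
s(\tr q(a))=q(1)+q(a)-2q(2)+2=q(a).\qedhere
\]
\end{proof}

The induction in the next proof follows Serre's proof of the splitting principle for \'etale algebras~\cite[\S24]{GMS}.

\begin{prop}\label{prop:pi0}
The map $\tr\colon\upi_0G\to\uGW$ is an isomorphism. The unit map $\unit_\C\to R$ is an isomorphism on $\upi_0$.
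\end{prop}

\begin{proof}
\emph{Step 1: fields.} For an \'etale algebra $E$ over a field $F/k$, put
\[
\delta(E)=[E]-s(\tr[E])\in\pi_0G(F).
\]
This is additive in $E$ and compatible with field extensions. We prove that $\delta(E)=0$ by induction on the degree $n$ of $E$, for all $F$ at once. By Lemma~\ref{lm:section} we may assume that $n\geqslant3$.

Since $F$ is infinite, $E=F[x]/(f)$ for a monic separable polynomial $f$. In the affine space $\A^n_F$ of monic polynomials of degree $n$, let $\Sigma$ be the closed subset of those with at most $n/2$ distinct roots. It has dimension $\lfloor n/2\rfloor\leqslant n-2$ and does not contain $f$. So the lines joining $f$ to points of $\Sigma$ lie in a proper closed subset. The polynomials with $n$ distinct roots in $F$ are dense, so we can choose one of them, $g$, such that the line
\[
f_t=(1-t)f+tg
\]
does not meet $\Sigma$. Then every geometric member of this family has a simple root.

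Let $\xi=\delta\big(F(t)[x]/(f_t)\big)$. For each closed point $P$ we construct a lift $\xi_P$.

If $f_t$ is separable at $P$, then $E_P=\Oo_P[x]/(f_t)$ is finite \'etale over $\Oo_P$. Its trace form has a diagonalization $\langle u_1,\dots,u_n\rangle$ with $u_i\in\Oo_P^\times$. Put
\[
\xi_P=[E_P]-\sum_{i=1}^n\big(q(2u_i)-q(2)+1\big).
\]
This agrees with $\xi$ over $K_P$, and it specializes to $\delta$ of the fiber over $P$.

If $f_t$ is not separable at $P$, then its reduction at $P$ has both a simple root and a multiple root. Separating the simple roots from the others writes this reduction as a product of two coprime nonconstant monic polynomials over the residue field. By Hensel's lemma, $K_P[x]/(f_t)$ is a product of two \'etale algebras of smaller degree. So $\xi$ vanishes over $K_P$ by induction, and we put $\xi_P=0$.

Lemma~\ref{lm:glue}, applied to the points $0$ and $1$, now gives $\delta(E)=\delta(F^n)=0$.

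The map $\FEt^{\gp}\to G$ is an epimorphism on $\upi_0$ by~\cite[\S2, Corollary~3.22]{MV}. Hence the classes $[E]$ generate $\pi_0G(F)$, and $s$ is surjective. Since $\tr\circ s=\mathrm{id}$, the map $\tr\colon\pi_0G(F)\to\GW(F)$ is bijective.

\emph{Step 2: sheaves.} The stalks of $\uGW$ are generated by the forms $\langle u\rangle=\tr(q(2u)-q(2)+1)$, so $\tr$ is an epimorphism of sheaves. The fiber of $G\to\uGW$ is a pointed motivic space, and by Step~1 its sections over every field are connected. Such a motivic space is connected, by~\cite[Lemma~6.1.3]{MorelConn}. Hence $\upi_0G\simeq\uGW$.

In particular, $\upi_0G$ is strictly $\A^1$-invariant. Lemma~\ref{lm:deloop} then gives $G\simeq\Omega^\infty\unit_\C$, and the second assertion follows from the first.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both $\unit_\C$ and $R$ are connective, and by Proposition~\ref{prop:pi0} the unit map induces an equivalence $\tau_{\leqslant0}\unit_\C\simeq\tau_{\leqslant0}R$. By Lemma~\ref{lm:t}, the tensor product of a connective object and a $1$-connective object is $1$-connective. So for every $E\in\C_{\geqslant0}$ we have
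\[
\upi_0(E)\simeq\upi_0(E\otimes\tau_{\leqslant0}\unit_\C)\simeq\upi_0(E\otimes\tau_{\leqslant0}R)\simeq\upi_0(E\otimes R).
\]

The cofiber $C$ of $\unit_\C\to R$ is connective. Suppose that it is $n$-connective. Taking $E=\Sigma^{-n}C$ and using Corollary~\ref{cor:idempotent}, we find
\[
\upi_n(C)\simeq\upi_n(C\otimes R)=0,
\]
so $C$ is $(n+1)$-connective. Thus all homotopy sheaves of $C$ vanish, and $C=0$. Therefore $R\simeq\unit_\C$, and $\epsilon^*$ is an equivalence by Proposition~\ref{prop:projection}.
\end{proof}

\end{document}
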